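\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{cyc}{Cyclicity Theorem}
\newtheorem*{ellthm}{Cyclicity Theorem for Elliptic Surfaces}
\newtheorem*{spl}{Splitting Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{fact}[equation]{}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\bar{\mathbb Q}_\ell}
\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}\newcommand{\cK}{\mathcal K}
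\newcommand{\cG}{\mathcal G}\newcommand{\OO}{\mathcal O}
\newcommand{\so}{\mathfrak{so}}\newcommand{\mm}{\mathfrak m}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cores}{cor}\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[Cyclicity over surfaces]{Cyclicity of Division Algebras over Surfaces\\ and the Tate Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Preface}

A finite-dimensional division algebra is a crossed product if one of its maximal subfields is Galois over the centre. It is cyclic if the Galois group can be taken cyclic. Over a global field all division algebras are cyclic. Amitsur \cite{Am} found the first noncrossed products in 1972, and it has been asked ever since how simple the centre of such an algebra can be, and how small its index.

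Brussel \cite{Br1,Br2} found noncrossed products over $F(t)$ for global fields $F$, for instance over $\Q(t)$ and $\F_q(x,y)$. Hanke \cite{Ha} identified the examples of \cite{Br1} as twisted function fields. He also showed that the construction needs a shortage of roots of unity: a twisted function field in one variable over a symbol algebra with global centre is always a crossed product. This leaves open what happens to an \emph{arbitrary} division algebra over $\F_q(x,y)$ when all roots of unity are adjoined. The centre then becomes the function field $K$ of a surface over an algebraically closed field.

Over such a field, index and exponent agree away from the characteristic, by theorems of de Jong \cite{dJ} and Lieblich \cite{Li}. Much less is known about cyclicity. It is classical in degrees $2$ and $3$. For degrees $4$ and $8$ see Rowen \cite{Ro}; degree $4$ is due to Rost, Serre and Tignol. Degree $5$ has just been settled, over every field, by Belmans and Van den Bergh \cite{BV}. In higher degree there are results for algebras on the plane that ramify along special curves of small degree, see \cite{VdB,KRTY}. For a prime degree $\geq 7$ the question is a case of Albert's cyclicity problem \cite[Problem 1.1]{ABGV}. Saltman \cite{Sa} solved that problem for $p$-adic curves, in degrees $\neq p$, by splitting the ramification with a cyclic extension. This suffices there because no unramified classes exist. On a surface the ramification is easy to split, and the whole difficulty lies in the unramified class that remains.

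The goal of this work is to remove that class when the ground field is $k=\bar\F_p$. Throughout, $p$ is odd.

\begin{cyc}
Assume the Tate conjecture for divisors on surfaces over finite fields of characteristic $p$. Let $K$ be the function field of a surface over $\bar\F_p$, and let $D$ be a central $K$-division algebra of degree prime to $p$. If the degree is odd, then $D$ is cyclic. If it is even, then $M_2(D)$ is cyclic.
\end{cyc}

In particular, the Tate conjecture gives a positive answer to Albert's problem over these fields in every prime degree $\neq p$. For elliptic surfaces the conjecture can be avoided.

\begin{ellthm}
Let $p\geq 5$, and let $S$ be an elliptic surface over $\bar\F_p$ with a section and with nonconstant $j$-invariant. Let $D$ be a central division algebra over the function field of $S$, of odd degree prime to $p$. If $D$ is unramified on $S$, or ramifies only along smooth fibres, then $D$ is cyclic.
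\end{ellthm}

The first theorem is conditional, and I have not been able to remove the hypothesis in general. The second is unconditional. Nothing is proved here about complex surfaces, or about Albert's problem over arbitrary fields.

The proof first produces a dihedral splitting field. Let $T_n$ be the Chebyshev polynomial, defined by $T_n(u+u^{-1})=u^n+u^{-n}$.

\begin{spl}
Assume the Tate conjecture as above. If $\alpha\in\Br(K)$ has prime power exponent $n>2$ prime to $p$, then there is a $t\in K$ such that $\alpha$ is split by the extension $K(z)$ with $T_n(z)=t$.
\end{spl}

Cyclicity then follows from the theorem of Rowen and Saltman \cite{RS} that dihedral algebras are cyclic. The reason for passing through dihedral groups is that their representations are orthogonal. We let $t$ move in a linear system, chosen so that the new part of the $\ell$-adic cohomology of the surface $T_n(z)=t$ is a sum of orthogonal spaces of \emph{odd} dimension. A Frobenius element of determinant $1$ fixes a line in each of them. The central step, Theorem \ref{thm:density}, shows that these lines are $\ell$-adically dense as $t$ varies. They can therefore be steered to contain a class that reduces to $\alpha$ modulo $n$. If that class is algebraic, then $\alpha$ is split. This last step is the only use of the Tate conjecture. For elliptic surfaces, Heegner points supply the algebraic classes.

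Several of the ideas have been used before. Tate classes forced by the sign of a functional equation are well known; Ulmer \cite{Ul} uses them to obtain large ranks in Kummer towers. The closest earlier work is that of Frei, Hassett and V\'arilly-Alvarado \cite{FHV}. They combine such classes with large monodromy to kill a Brauer class on a K3 surface over a number field after reduction modulo many primes. Here the surface stays fixed and a cover of it moves. The computation of monodromy by moments is the method of Larsen and Katz \cite{Ka}. Heegner points were used to split genus one curves by \c{C}iperiani and Wiles \cite{CW}.

\setcounter{section}{-1}
\section{Preliminaries and Notation}

We fix an odd prime $p$, the field $k=\bar\F_p$, a prime $\ell\neq p$ and an isomorphism $\Qb\cong\C$. For a field $K\supseteq k$ and $n$ prime to $p$, we write $(a,b)_n\in\Br(K)$ for the class of the symbol algebra of degree $n$, and call it a \emph{symbol of degree $n$}. Brauer groups are written additively. A sum of symbols of coprime degrees $n_1,n_2$ is a symbol of degree $n_1n_2$.

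Cohomology of a variety means \'etale cohomology over $k$. The Euler characteristic is denoted by $e(\cdot)$ and geometric Frobenius by $\Fr$. We use Artin's vanishing theorem: a constructible sheaf on an affine variety of dimension $d$ has no cohomology above degree $d$. We also use generic base change \cite{De1}, and the bounds on weights and the geometric semisimplicity of pure lisse sheaves from \cite{De2}. The Tate conjecture \cite{Ta} is meant in the following form.

\begin{fact}\label{tate}
(Conjecture.) For a smooth projective surface $X$ over a finite subfield of $k$, the Frobenius invariants in $H^2(X,\Q_\ell(1))$ are spanned by classes of divisors.
\end{fact}

Two further theorems will be quoted. The first is due to Guralnick and Tiep \cite[Theorem 1.4]{GT}. The number $105$ in it is the eighth moment of the orthogonal group.

\begin{fact}\label{gt}
Let $W$ be a complex orthogonal space of dimension $\geq5$, and let $G\subseteq O(W)$ be a Zariski closed subgroup with reductive identity component. If $\dim (W^{\otimes 8})^G\leq105$, then $G\supseteq SO(W)$.
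\end{fact}

The second is needed only in \S\ref{sec:ell}.

\begin{fact}\label{gz}
Let $F_0$ be a global function field of characteristic $\geq5$, and let $E/F_0$ be an elliptic curve with nonconstant $j$-invariant. Let $F_0'/F_0$ be a quadratic extension, and let $\Omega$ be a finite order idele class character of $F_0'$ that is trivial on the ideles of $F_0$. Suppose that $F_0'/F_0$ and $\Omega$ are unramified at the places of additive, potentially good reduction. If $L(s,E/F_0',\Omega)$ has a simple zero at $s=1$, then $\Omega$ or $\Omega^{-1}$ occurs in $E(F_0'^{\,\mathrm{ab}})\otimes\C$.
\end{fact}

This is the rank one consequence of Qiu's Gross--Zagier--Zhang formula \cite[Theorem 1.2.1, \S\S1.2.4--1.2.5]{Qi}. The local root numbers single out an odd set of places. Under our hypotheses $E$ is potentially multiplicative at each of them, because the other bad places have conductor exponent $2$. Hence $E$ is parametrized by the modular curve of the quaternion algebra ramified at this set. The local periods are nonzero by the theorem of Tunnell and Saito, so the formula gives a Heegner point of nonzero height.

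\section{Chebyshev extensions}

\subsection{Algebras with a Chebyshev splitting field}
For odd $n$ the following lemma is a case of the theorem of Rowen and Saltman \cite{RS}; see also Mammone and Tignol \cite{MT}. We include a proof, since even $n$ will occur too.

\begin{lemma}\label{lem:dihedral}
Let $K\supseteq k$ be a field, $n$ prime to $p$, and $t\in K$. Suppose that $t^2-4$ is not a square and that $T_n(Z)-t$ is irreducible, with root $z$. If $K(z)$ splits $\beta\in\Br(K)$, then $2\beta$ is a symbol of degree $n$.
\end{lemma}
\begin{proof}
Let $\theta^2=t^2-4$ and $K'=K(\theta)$. Write $N$ and $\cores$ for norm and corestriction from $K'$ to $K$. All symbols have degree $n$. Since $-1$ is an $n$-th power, signs in symbols can be ignored and $(c,c)=0$. If $A,B\in K'^\times$ and $c=A-B\in K^\times$, then the Steinberg relation gives $(A/c,B/c)=0$. Hence $(A,B)=(A,c)+(c,B)$, and the projection formula gives
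\begin{equation}\label{eq:cor}
\cores(A,B)=(NA/NB,\;A-B).
\end{equation}

Let $a=(t+\theta)/2$ and $x=t+2$. Then $a+a^{-1}=t$, $Na=1$ and $a=(x+\theta)/(x-\theta)$. If $u^n=a$, then $T_n(u+u^{-1})=t$. So $K'(u)$ splits $\beta$, and $\beta_{K'}=(a,b)$ for some $b\in K'^\times$. Thus $2\beta=\cores(a,b)$.

Since $Na=1$, factors of $b$ from $K^\times$ do not matter. We may therefore assume $b=y+\theta$ with $y\in K$, the case $b\in K$ being trivial. Then
\[2\beta=\cores(x+\theta,\,y+\theta)-\cores(-x+\theta,\,y+\theta).\]
Let $c=N(x+\theta)/N(y+\theta)$. If $y\neq\pm x$, then \eqref{eq:cor} gives $2\beta=\bigl(c,\frac{x-y}{x+y}\bigr)$. If $y=\pm x$, then one term has equal entries and the other vanishes by \eqref{eq:cor}, because $c=1$.
\end{proof}

\subsection{The Chebyshev sheaf}\label{sec:sheaf}
From now on, until further notice, $n>2$ is a power of $\ell$, and $\F_q$ is a finite subfield of $k$ containing $\mu_n$. Let $\tau:\A^1\to\A^1$ be the map $z\mapsto T_n(z)$. Its Galois closure is given by $z=u+u^{-1}$. Over $\F_q$, as over $k$, the Galois group is the dihedral group of the substitutions $u\mapsto\zeta u^{\pm1}$ with $\zeta\in\mu_n$. The inertia groups at $\pm2$ are generated by reflections, the inertia group at $\infty$ is $\mu_n$, and there is no other ramification. Define
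\[\cC=\tau_*\Z_\ell/\Z_\ell .\]
The trace $\tr:\tau_*\Z_\ell\to\Z_\ell$ sends $1$ to $n$. It therefore induces maps
\[\sigma:\cC\to\Z/n,\quad c\mapsto\tr(c),\qquad\qquad
\iota:\cC\to\tau_*\Z_\ell,\quad c\mapsto \tr(c)-nc ,\]
and
\begin{equation}\label{eq:iota}
\iota\bmod n\ \text{ is the composite of $\sigma$ with the inclusion }\Z/n\to\tau_*\Z/n .
\end{equation}
The map $\sigma$ is onto at each point that has an unramified preimage under $\tau$. So $\sigma$ is onto for odd $n$. For even $n$ its cokernel is supported at $-2$.

The permutation representation of the dihedral group is multiplicity free. Hence
\[\cC\otimes\Qb=\bigoplus_\chi\rho_\chi ,\]
where $\chi$ runs through the nontrivial characters of $\mu_n$ up to inversion. The $\rho_\chi$ are the direct images, from $\A^1\setminus\{\pm2\}$, of pairwise different irreducible real representations. If $\chi^2\neq1$, then $\rho_\chi$ has rank $2$ and its stalks at $\pm2$ have dimension $1$. If $\chi^2=1$, then $\rho_\chi$ has rank $1$ and belongs to the double cover branched at $-2$ and $\infty$. At $\infty$, every $\rho_\chi$ is a sum of nontrivial tame characters. The decomposition $\tau_*\Qb=\Qb\oplus\bigoplus\rho_\chi$ is orthogonal for the trace form. The algebra
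\[R=\End(\cC\otimes\Q_\ell)\]
is a product of finite extensions of $\Q_\ell$, and its homomorphisms to $\Qb$ are indexed by the $\chi$.

Since $\tau$ induces an isomorphism on $H^*_c(\A^1,\Qb)$, we have
\begin{equation}\label{eq:acyclic}
H^*_c(\A^1,\rho_\chi)=0 .
\end{equation}
For a finite extension $\F_Q$ of $\F_q$ and $a\in\F_Q$, let $\rho_\chi(a)$ be the trace of Frobenius on the stalk at $a$. This is a real number of absolute value $\leq2$. By \eqref{eq:acyclic}, and by Chebotarev's theorem with the orthogonality relations,
\begin{equation}\label{eq:orth}
\sum_{a\in\F_Q}\rho_\chi(a)=0,\qquad
\lim_{Q\to\infty}\frac1Q\sum_{a\in\F_Q}\rho_\chi(a)\rho_{\chi'}(a)=
\begin{cases}1&\text{if }\chi=\chi',\\0&\text{otherwise.}\end{cases}
\end{equation}

\section{Frobenius invariants in odd families}

This section isolates the argument that is common to both cyclicity theorems.

\begin{defn}\label{def:odd}
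Let $M$ be an affine space over $\F_q$ and $M^\circ\subseteq M$ a dense open subset. An \emph{odd family} is a lisse $\Z_\ell$-sheaf $\cL$ on $M^\circ$, together with an action of $R$ on $\cW=\cL\otimes\Q_\ell$ and a perfect symmetric pairing $\cW\otimes\cW\to\Q_\ell$, subject to two conditions.
\begin{enumerate}
\item The decomposition $\cW\otimes\Qb=\bigoplus\cW_\chi$ under $R$ is orthogonal. Each $\cW_\chi$ is pure of weight $0$ and has odd rank $\geq5$.
\item For each finite extension $\F_Q$ of $\F_q$ there are a finite set $X_Q$, real numbers $c_x$ and affine linear functions $t\mapsto t(x)$ from $M(\F_Q)$ to $\F_Q$, for $x\in X_Q$, as follows. Any eight or fewer of the functions are jointly surjective. As $Q\to\infty$, we have $\max|c_x|\to0$, $\sum c_x^2\to1$ and
\[\Tr(\Fr_t\mid\cW_\chi)=\sum_{x\in X_Q}c_x\,\rho_\chi(t(x))+o(1)\]
uniformly in $t\in M^\circ(\F_Q)$.
\end{enumerate}
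\end{defn}

Fix an odd family. Write $L,W,W_\chi$ for the stalks at a geometric point, and $\Gamma$ for the image of the geometric fundamental group of $M^\circ$ in $GL(W)$.

\subsection{The monodromy group}

\begin{lemma}\label{lem:moments}
We have $\dim(W_\chi^{\otimes8})^\Gamma\leq105$, and $\dim(W_\chi^{\otimes2}\otimes W_{\chi'}^{\otimes2})^\Gamma\leq1$ for $\chi\neq\chi'$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be lisse and pure of weight $0$ on $M^\circ$. By the trace formula and Deligne's bound, the mean of $\Tr(\Fr_t\mid\mathcal E)$ over $M^\circ(\F_Q)$ is the trace of $\Fr_Q$ on the geometric coinvariants, up to $O(Q^{-1/2})$. The eigenvalues there have absolute value $1$, so they all tend to $1$ along some sequence of $Q$. By semisimplicity, the dimension of the geometric invariants is therefore at most the upper limit of the mean of $|\Tr(\Fr_t\mid\mathcal E)|$.

Put $S_\chi(t)=\sum c_x\rho_\chi(t(x))$ for all $t\in M(\F_Q)$. The proportion of such $t$ that lie in $M^\circ$ tends to $1$. So it suffices to show that the means over $M(\F_Q)$ of the nonnegative functions $S_\chi^8$ and $S_\chi^2S_{\chi'}^2$ tend to $105$ and $1$. The error $o(1)$ is then absorbed by H\"older's inequality.

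Any eight of the values $t(x)$ are independent and uniformly distributed. Expand $S_\chi^8$. By \eqref{eq:orth}, a term in which some $x$ occurs exactly once has mean $0$. The remaining terms in which some $x$ occurs at least three times contribute $O(\max|c_x|)$. The other terms are grouped by the $105$ pairings of eight factors, and each pairing contributes $1+o(1)$. For $S_\chi^2S_{\chi'}^2$ there are three pairings. By \eqref{eq:orth}, one contributes $1+o(1)$ and the other two contribute $o(1)$.
\end{proof}

Write $R=\prod R_i$ with fields $R_i$, and accordingly $W=\bigoplus W_i$. The pairing is $\sum\Tr_{R_i/\Q_\ell}b_i$ for unique nondegenerate symmetric $R_i$-bilinear forms $b_i$ on the $W_i$. The dimension of $W_i$ over $R_i$ is odd and at least $5$. The arithmetic fundamental group of $M^\circ$ acts through the $\ell$-adic Lie group $\mathbf O=\prod O(W_i,b_i)$.

\begin{prop}\label{prop:open}
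$\Gamma$ is open in $\mathbf O$.
\end{prop}
\begin{proof}
Regard $\mathbf O$ as an algebraic group over $\Q_\ell$. Over $\Qb$ it becomes $\prod O(W_\chi)$. Let $G$ be the Zariski closure of $\Gamma$. Its identity component is reductive, by purity. By Lemma \ref{lem:moments} and \ref{gt}, the Lie algebra $\mathfrak g$ of $G_{\Qb}$ maps onto each of the simple algebras $\so(W_\chi)$.

Suppose that $\mathfrak g$ does not map onto $\so(W_\chi)\oplus\so(W_{\chi'})$ for some $\chi\neq\chi'$. By Goursat's lemma its image is the graph of an isomorphism. The graph is $G$-stable, so $\Lambda^2W_\chi\cong\Lambda^2W_{\chi'}$ as $G$-modules. This gives an invariant in $W_\chi^{\otimes2}\otimes W_{\chi'}^{\otimes2}$ besides the product of the two symmetric forms, contrary to Lemma \ref{lem:moments}. A subalgebra of a product of simple Lie algebras that maps onto all pairs of factors is the whole product \cite{Ri}. Hence $G$ contains the identity component of $\mathbf O$.

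The Lie algebra of the compact $\ell$-adic group $\Gamma$ is a $\Q_\ell$-subspace of $\bigoplus\so(W_i)$. It is stable under $\Gamma$, hence under $G$, so it is an ideal. Each $\so(W_i)$ is simple over $\Q_\ell$, and $\Gamma$ has infinite image in each $O(W_i)$. Thus the ideal is everything.
\end{proof}

\subsection{The density theorem}

\begin{theorem}\label{thm:density}
Let $\cL$ be an odd family, $A$ a finite abelian group killed by $n$, and $\varphi:\cL\to A$ a morphism to the constant sheaf. For every $a$ in the image of $\varphi$ there are a finite extension $\F_Q$ of $\F_q$, a point $t\in M^\circ(\F_Q)$ and an element $w$ of the geometric stalk $\cL_t$ such that
\begin{enumerate}
\item $\varphi(w)=a$,
\item the image of $w$ in $\cW_t$ is fixed by $\Fr_t$,
\item $1$ is a simple root of the characteristic polynomial of $\Fr_t$ on each $\cW_\chi$.
\end{enumerate}
\end{theorem}
\begin{proof}
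Choose $v\in L$ with $\varphi(v)=a$. The image of $v+nL$ in $W$ is open, and $\varphi$ is constant on $v+nL$. So we may assume that the components $v_i\in W_i$ satisfy $b_i(v_i,v_i)\neq0$. The complement $v_i^\perp$ is nondegenerate of even dimension. Hence there is an $X_i\in\so(W_i)$ that kills $v_i$ and is invertible on $v_i^\perp$. For large $s$, the element $\gamma=(\exp(\ell^sX_i))_i$ lies in $\Gamma$ by Proposition \ref{prop:open}. On each $W_i$ it has determinant $1$, it fixes $v_i$, and $1$ is a simple root of its characteristic polynomial over $R_i$.

Let $g=(g_i)\in\mathbf O$ be close to $\gamma$. Then $\det g_i=1$. Since $W_i$ has odd dimension, $1$ is an eigenvalue of $g_i$. So the characteristic polynomial of $g_i$ is $(Y-1)h_i(Y)$, and $h_i(1)\neq0$ by continuity. The vector
\[v_g=\sum_i h_i(1)^{-1}h_i(g_i)\,v_i\]
is fixed by $g$ and depends continuously on $g$. For $g=\gamma$ it is the image of $v$. Hence $v_g$ lies in the image of $v+nL$ for all $g$ in an open neighbourhood of $\gamma$.

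By Chebotarev's theorem \cite{Se}, Frobenius elements of closed points are dense in $\pi_1(M^\circ)$. So there are a closed point $t$ and an \'etale path identifying $\cL_t$ with $L$, under which $\Fr_t$ becomes such a $g$. The path respects $\varphi$, because $A$ is constant. Take $w\in v+nL$ with image $v_g$.
\end{proof}

\section{Division algebras over surfaces}

Let $K$ be the function field of a surface over $k$, and let $\alpha\in\Br(K)$ have exponent $n$. We attach an odd family to $\alpha$.

\subsection{A linear system with a prescribed node}
Choose a smooth projective model $S$ of $K$ and a reduced divisor $Z$ with strict normal crossings such that $\alpha\in\Br(S\setminus Z)$. Let $H$ be very ample. For large $m$, choose a smooth curve $Z'\in|mH-Z|$ such that $\Delta=Z+Z'$ has strict normal crossings. Then $U=S\setminus\Delta$ is affine. Fix a lift $\wt\alpha\in H^2(U,\mu_n)$ of $\alpha$.

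Let $g$ be the arithmetic genus of $\Delta$ and $\nu$ its number of nodes, so that $e(\Delta)=2-2g+\nu$. Put
\[e_0=2-2g-\Delta^2,\qquad \delta=e(U)-e_0=e(S)+4g-4-\nu+\Delta^2 .\]
Here $g\geq0$, $\Delta^2=m^2H^2$, and $\nu$ grows at most linearly in $m$. We take $m\geq10$ so large that $\delta\geq6$. Since $m\geq 10$, the sections of $\OO(\Delta)$ restrict onto every finite subscheme of length $\leq11$.

Let $\epsilon=1$ if $\delta$ is odd, and $\epsilon=-1$ if $\delta$ is even. Choose a point $P\in U$ and define the affine space
\[M=\{\,t\in H^0(S,\OO(\Delta))\mid t-2\epsilon\in\mm_P^2\,\}.\]
Its points are regular functions on $U$. We enlarge $\F_q$ so that all these data are defined over it and $\Gal(k/\F_q)$ acts trivially on $H^2(U,\mu_n)$.

For $t\in M(k)$, let $C_\pm$ be the zero divisor of $t\mp2$, viewed as a section of $\OO(\Delta)$. Call $t$ \emph{good} if the following holds. The curves $C_\pm$ are smooth, except for an ordinary node of $C_\epsilon$ at $P$, and they meet $\Delta$ transversally in smooth points of $\Delta$. Note that $C_+\cap\Delta=C_-\cap\Delta$. We call these $\Delta^2$ points the base points.

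The good $t$ contain a dense open subset $M^\circ$ of $M$. Indeed, jets can be prescribed freely. A singularity of $C_\pm$ at a given point of $U\setminus\{P\}$ imposes three conditions. A tangency at a given smooth point of $\Delta$ imposes two. Passing through a node of $\Delta$, or having a degenerate Hessian at $P$, imposes one.

For good $t$ let
\[\pi:Y_t=\{(x,z)\in U\times\A^1\mid T_n(z)=t(x)\}\longrightarrow U .\]
Since $t$ has simple poles along $\Delta$, the polynomial $T_n(Z)-t$ is irreducible, and $Y_t$ is integral with function field $K(z)$. Since $C_\pm$ are reduced, $t^2-4$ is not a square. The only singularities of $Y_t$ are ordinary double points above $P$. These are quotient singularities, so $Y_t$ satisfies Poincar\'e duality with $\Q_\ell$-coefficients.

\subsection{The cohomology of the covers}

\begin{lemma}\label{lem:coh}
Let $t$ be good, and put $W_\chi=H^2(U,t^*\rho_\chi(1))$.
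\begin{enumerate}
\item The maps $H^i_c(U,t^*\rho_\chi)\to H^i(U,t^*\rho_\chi)$ are isomorphisms, and both groups vanish for $i\neq2$.
\item Cup product is a perfect symmetric pairing on $W_\chi$, and $W_\chi$ is pure of weight $0$.
\item The dimension of $W_\chi$ is odd and at least $5$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j:U\to S$ be the inclusion. For the isomorphism in (1) we show that $Rj_*t^*\rho_\chi$ has zero stalk at each $x\in\Delta$.

If $x$ is not a base point, then $1/t$ is a local equation of $\Delta$. Near $x$, the sheaf $t^*\rho_\chi$ is then a sum of tame rank one sheaves with nontrivial monodromy around each branch of $\Delta$. Such sheaves have no local cohomology on the complement of $\Delta$.

If $x$ is a base point, then $t-2=\xi/\eta$ for local coordinates $\xi,\eta$ with $\Delta=\{\eta=0\}$. Blow up $x$. Let $\Lambda$ be the exceptional curve and $\wt\jmath$ the inclusion of $U$ into the blow-up. The function $t$ identifies $\Lambda$ with $\PP^1$. Along $\Lambda\setminus\{\infty\}$ we have coordinates $(t,\eta)$ with $\Lambda=\{\eta=0\}$. There the sheaves $R^i\wt\jmath_*t^*\rho_\chi$ restrict to $\rho_\chi$ for $i=0$, to $\rho_\chi(-1)$ for $i=1$, and to $0$ otherwise. At $\infty$ they vanish, because of the monodromy around the strict transform of $\Delta$. By proper base change, the stalk at $x$ is the cohomology of $\Lambda$ with coefficients in $R\wt\jmath_*t^*\rho_\chi$. It vanishes by \eqref{eq:acyclic}.

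The sheaf $t^*\rho_\chi$ is an orthogonal direct summand of $\pi_*\Qb$. So Poincar\'e duality on $Y_t$ pairs $H^i_c(U,t^*\rho_\chi)$ perfectly with $H^{4-i}(U,t^*\rho_\chi)$. Artin vanishing now gives the rest of (1), and we get the pairing in (2). The weights of $W_\chi$ are $\leq0$ by Deligne's bound for $H^2_c$. By self-duality they are $0$.

For (3), note that $C_\epsilon\cap U$ has Euler characteristic $e_0+1$, and $C_{-\epsilon}\cap U$ has Euler characteristic $e_0$. A lisse sheaf whose monodromy group has order prime to $p$ has the same Euler characteristic as a constant sheaf of the same rank \cite{Il}. We stratify $U$ by the two disjoint curves $C_\pm\cap U$. If $\chi^2\neq1$, this gives
\[\dim W_\chi=2\bigl(e(U)-2e_0-1\bigr)+(2e_0+1)=2\delta-1 .\]
If $\chi^2=1$, then $\dim W_\chi=e(U)-e(C_-\cap U)$. This is $\delta$ for $\epsilon=1$ and $\delta-1$ for $\epsilon=-1$. It is odd by the choice of $\epsilon$.
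\end{proof}

The next proposition is unconditional.

\begin{prop}\label{prop:invariant}
There are a good $t\in M(\F_Q)$, for some $\F_Q$, and a class $y\in H^2(Y_t,\Z_\ell(1))$ with the following properties. The reduction of $y$ modulo $n$ is $\pi^*\wt\alpha$. The image of $y$ in $H^2(Y_t,\Q_\ell(1))$ comes from a Frobenius invariant class in $H^2_c(Y_t,\Q_\ell(1))$.
\end{prop}
\begin{proof}
By generic base change we can shrink $M^\circ$ so that the groups $H^2(U,t^*\cC(1))$ are the stalks of a lisse sheaf $\cL$ on $M^\circ$. By Lemma \ref{lem:coh}, $\cL\otimes\Q_\ell$ agrees with the corresponding direct image with compact supports. With the cup product it satisfies condition (1) of Definition \ref{def:odd}. The trace formula gives
\[\Tr(\Fr_t\mid W_\chi)=\frac1Q\sum_{x\in U(\F_Q)}\rho_\chi(t(x)).\]
So condition (2) holds with $X_Q=U(\F_Q)\setminus\{P\}$ and $c_x=1/Q$. The joint surjectivity holds because eight points and the first infinitesimal neighbourhood of $P$ have length $11$. Thus $\cL$ is an odd family.

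The map $\sigma$ induces a morphism $\varphi:\cL\to H^2(U,\mu_n)$, and we claim that it is onto. Since $U$ is affine, $H^3(U,t^*\ker\sigma)=0$. The pullback of the cokernel of $\sigma$ is supported on the affine curve $C_-\cap U$, so its $H^2$ vanishes too. This proves the claim.

Apply Theorem \ref{thm:density} with $a=\wt\alpha$ to get $t$ and $w$. Put
\[y=\iota_*w\in H^2(U,t^*\tau_*\Z_\ell(1))=H^2(Y_t,\Z_\ell(1)).\]
By \eqref{eq:iota}, $y$ reduces to $\pi^*\wt\alpha$. Rationally, $y$ is Frobenius invariant and lies in the summand $\bigoplus W_\chi$. On this summand, cohomology with and without compact supports agree.
\end{proof}

\subsection{Splitting and cyclicity}

\begin{theorem}\label{thm:split}
Assume \ref{tate}. For $t$ as in Proposition \ref{prop:invariant}, the field $K(z)$ splits $\alpha$.
\end{theorem}
\begin{proof}
Let $\bar Y$ be a projective compactification of $Y_t$ over $\F_Q$, and let $X\to\bar Y$ be a resolution of singularities. The maps $H^2_c(Y_t)\to H^2(\bar Y)\to H^2(X)$ commute with Frobenius. So there is an invariant class in $H^2(X,\Q_\ell(1))$ that agrees with the rational class of $y$ on a common dense open subset of $X$ and $Y_t$. By \ref{tate} it is a combination of divisor classes. After removing these divisors, we obtain a smooth dense open $Y'\subseteq Y_t$ on which $y$ is torsion.

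The Kummer sequences give a map from $H^2(Y',\Z_\ell(1))$ to the Tate module $T_\ell\Br(Y')$. A Tate module is torsion free, so $y$ maps to $0$. The component of this image in $\Br(Y')[n]$ is the Brauer class of $y\bmod n$, which is the pullback of $\alpha$.
\end{proof}

This proves the Splitting Theorem. In the rest of this section $n$ need not be a prime power.

\begin{theorem}\label{thm:main}
Assume \ref{tate} for all $\ell\neq p$. Let $\alpha\in\Br(K)$ have exponent $n$ prime to $p$. Then $\alpha$ is a symbol of degree $n$ if $n$ is odd, and a symbol of degree $2n$ if $n$ is even.
\end{theorem}
\begin{proof}
By primary decomposition we may assume that $n>1$ is a power of $\ell$. If $\ell$ is odd, then $\alpha=2\beta$ with $\beta$ of exponent $n$. If $\ell=2$, we use that $K$ has cohomological dimension $2$, so that $\Br(K)$ is $2$-divisible. Then $\alpha=2\beta$ with $\beta$ of exponent $2n$. In both cases apply Theorem \ref{thm:split} and Lemma \ref{lem:dihedral} to $\beta$.
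\end{proof}

Now let $D$ be a central $K$-division algebra of degree prime to $p$ and of exponent $n$. If $n$ is odd, then $D$ is similar to a symbol algebra of degree $n$. Since $n$ divides the degree of $D$, the two algebras are isomorphic. If $n$ is even, then $D$ has degree $n$ by \cite{dJ,Li}, and so $M_2(D)$ is a symbol algebra. This proves the Cyclicity Theorem.

\begin{cor}
Assume \ref{tate} for all $\ell\neq p$. Let $K_0$ be the function field of a geometrically integral surface over a finite field $\F$ of characteristic $p$. Let $A$ be a central simple $K_0$-algebra of odd degree prime to $p$. Then $A\otimes_\F\F'$ is a cyclic algebra for some finite extension $\F'$ of $\F$.
\end{cor}
\begin{proof}
A symbol of degree $n$ is also a symbol of degree $nn'$, for any $n'$ prime to $p$. So $A\otimes_\F k$ is a symbol algebra by Theorem \ref{thm:main}. Its two generators are defined over a finite extension of $\F$.
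\end{proof}

\begin{remark}
The conjecture is used only for the surfaces $T_n(z)=t$. By Theorem \ref{thm:density} (3), it is used only on summands of $H^2$ on which the Frobenius eigenvalue $1$ is simple. This is the case of analytic rank one, in which Heegner points are available for elliptic curves.
\end{remark}

\section{Division algebras over elliptic surfaces}\label{sec:ell}

No conjecture is assumed in this section. Let $p\geq5$. Let $S\to B$ be a smooth projective elliptic surface over $k$, with a section and with nonconstant $j$-invariant. Put $F=k(B)$ and $K=k(S)$, and let $E/F$ be the generic fibre.

\begin{theorem}\label{thm:ell}
Let $\alpha\in\Br(K)$ have odd exponent $n$ prime to $p$. Suppose that $\alpha$ is unramified outside finitely many smooth fibres of $S\to B$. Then $\alpha$ is a symbol of degree $n$.
\end{theorem}

As above, this implies the Cyclicity Theorem for Elliptic Surfaces. We may again assume that $n>1$ is a power of $\ell$. This time $t$ will be taken from $F$.

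\subsection{The family}
Let $\Sigma\subset B$ be the set of places of bad reduction of $E$. Let $P\in\Sigma$ be a pole of the $j$-invariant. Choose a reduced divisor $\Delta$ on $B\setminus\Sigma$, of degree $\geq2g(B)+10$, such that $\alpha$ is unramified over $U=B\setminus\Delta$. Put $U'=U\setminus\Sigma$. For $x\in B$, let $F_x$ be the quotient field of the Henselization of $B$ at $x$.

By Tsen's theorem $\Br(E)=H^1(F,E)$, and this is compatible with algebraic extensions of $F$. So we regard $\alpha$ as an element of $H^1(F,E)$. It vanishes over $F_x$ for every $x\in U$, since the restriction of $S$ to the Henselization at $x$ has trivial Brauer group \cite[Th\'eor\`eme 3.1]{Gr}. At a place of good reduction, $E(F_x)$ is $n$-divisible. Hence any lift $\wt\alpha\in H^1(F,E[n])$ of $\alpha$ lies in $H^1(U',E[n])$. We fix such a lift. Define
\[M=\{\,t\in H^0(B,\OO(\Delta))\mid t(P)=2\,\}.\]
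Call $t$ \emph{good} if it has a pole at each point of $\Delta$, all zeros of $t^2-4$ are simple, and $P$ is the only zero in $\Sigma$. By Riemann--Roch, sections of $\OO(\Delta)$ restrict onto every subscheme of length $\leq11$. So the good $t$ contain a dense open subset $M^\circ$. For good $t$, the element $t^2-4$ is not a square and $T_n(Z)-t$ is irreducible. This holds over $F$, and hence over the regular extension $K$ of $F$. We enlarge $\F_q$ so that all data are defined over it and $\Gal(k/\F_q)$ acts trivially on $H^1(U',E[n])$.

Let $\cT$ be the Tate module of $E$, as a lisse sheaf on $U'$, and let $\cV=\cT\otimes\Q_\ell$. For good $t$, let $W$ be the image of $H^1_c(U',\cV\otimes t^*\cC)$ in $H^1(U',\cV\otimes t^*\cC)$. It consists of the classes that vanish over $F_x$ for all $x\in\Sigma\cup\Delta$. Let $L$ be the preimage of $W$ in $H^1(U',\cT\otimes t^*\cC)$. After shrinking $M^\circ$, the groups $L$ are the stalks of a lisse sheaf $\cL$.

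\begin{lemma}\label{lem:ellodd}
$\cL$ is an odd family.
\end{lemma}
\begin{proof}
Let $\cG$ be the direct image of $\cV\otimes t^*\rho_\chi$ on $B$. Then $W_\chi=H^1(B,\cG)$. The sheaf $\cG$ is the direct image of its restriction to any dense open subset. Generically it is symplectic and pure of weight $-1$. So $W_\chi$ is orthogonal and pure of weight $0$ \cite[3.2.3]{De2}. The spaces for different $\chi$ are mutually orthogonal.

The sheaf $\cG$ is tame of rank $4$. The drop $4-\dim\cG_x$ is $4$ for $x\in\Delta$. In particular $H^0(B,\cG)=H^2(B,\cG)=0$. The drop is $2$ at the zeros of $t^2-4$ other than $P$. It is even at the points of $\Sigma\setminus\{P\}$, where $t^*\rho_\chi$ is unramified of rank $2$.

At $P$, inertia acts on $\cV$ by a nontrivial unipotent block times a character of order $\leq2$. It acts on $t^*\rho_\chi$ by the sum of the trivial and the quadratic character. So $\dim\cG_P=1$, and the drop is $3$. Therefore
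\[\dim W_\chi=4(2g(B)-2)+\sum_x(4-\dim\cG_x)\]
is odd and at least $5$.

For condition (2) take $X_Q=U'(\F_Q)$ and $c_x=-\Tr(\Fr_x\mid\cV)$. These numbers are real and $|c_x|\leq2Q^{-1/2}$. Since the $j$-invariant is nonconstant, $\cV$ is geometrically irreducible, and so $\sum c_x^2\to1$. The trace formula gives the required expression for $\Tr(\Fr_t\mid W_\chi)$. The points of $\Sigma$ contribute $O(Q^{-1/2})$.
\end{proof}

\begin{lemma}\label{lem:elllift}
The class $\wt\alpha$ lies in the image of the morphism $\varphi:\cL\to H^1(U',E[n])$ induced by $\sigma$.
\end{lemma}
\begin{proof}
Since $n$ is odd, $\sigma$ is onto. Let $\cK$ be the kernel of $\cT\otimes t^*\cC\to E[n]$. As $H^2(U',\cK)=0$, the class $\wt\alpha$ lifts to some $v\in H^1(U',\cT\otimes t^*\cC)$. We modify $v$ so that it lies in $L$. At $x\in\Delta$ there is no condition, because $H^1(F_x,\cV\otimes t^*\cC)=0$.

Let $x\in\Sigma$. Since $\alpha$ vanishes over $F_x$, the restriction of $\wt\alpha$ is the Kummer class of a point of $E(F_x)$. A nonzero multiple of this point lies in the identity component of the N\'eron model, whose group of integral points is $\ell$-divisible. So the $\ell$-adic Kummer class $\kappa_x\in H^1(F_x,\cT)$ of the point is torsion.

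The polynomial $T_n(Z)-t(x)$ has a simple root, which lifts to $F_x$. This root defines a section $s_x$ of $t^*\cC$ over $F_x$ with $\sigma(s_x)=1$. Then $\kappa_x\otimes s_x$ is a torsion class that lifts $\wt\alpha$ over $F_x$. Its difference with $v$ comes from $H^1(F_x,\cK)$.

The cokernel of $H^1(U',\cK)\to\bigoplus_{x\in\Sigma}H^1(F_x,\cK)$ embeds into $H^2(U,j_!\cK)$, where $j:U'\to U$. This group is zero because $U$ is an affine curve. So we can change $v$ by a class from $H^1(U',\cK)$ to make it torsion over each $F_x$ with $x\in\Sigma$.
\end{proof}

\subsection{Heegner points}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
By the two lemmas, Theorem \ref{thm:density} applies with $a=\wt\alpha$. It gives $t\in M^\circ(\F_Q)$ and $w\in L$. Put
\[F_0=\F_Q(B),\qquad F_0'=F_0(\sqrt{t^2-4}),\qquad u^n+u^{-n}=t,\qquad z=u+u^{-1}.\]
The extension $F_0(u)/F_0$ is dihedral of degree $2n$, as one sees from the inertia groups over $\Delta$ and $P$. It is unramified over $\Sigma\setminus\{P\}$. Each $\chi$ is a character of $\Gal(F_0(u)/F_0')=\mu_n$, and $t^*\rho_\chi$ is induced from it. As an idele class character, $\chi$ is trivial on the ideles of $F_0$, since the transfer from the dihedral group to $\mu_n$ is trivial. We have
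\[L(s,E/F_0',\chi)=\det(1-Q^{1-s}\Fr_t\mid W_\chi).\]
By Theorem \ref{thm:density} (3), this function has a simple zero at $s=1$. So by \ref{gz}, the representation $\rho_\chi$ occurs in $E(F_0(u))\otimes\Qb$. A reflection has a nonzero fixed vector in $\rho_\chi$. Hence the $\chi$-part of $E(F_0(z))\otimes\Qb$ is nonzero.

Let $B'$ be the curve $T_n(z)=t$ over $U'$. By the Lang--N\'eron theorem, $E(F(z))$ is finitely generated. So the Kummer map embeds $E(F(z))\otimes\Q_\ell$ into $H^1(B',\cV)$. Kummer classes are locally torsion, as in the proof of Lemma \ref{lem:elllift}. Thus the $\chi$-part of $E(F_0(z))\otimes\Qb$ embeds into the Frobenius invariants of $W_\chi$. These form a line, so the two spaces are equal.

It follows that $y=\iota_*w\in H^1(B',\cT)$ has a nonzero multiple in $E(F(z))\otimes\Z_\ell$. Its image in the torsion free module $T_\ell H^1(F(z),E)$ is therefore zero. By \eqref{eq:iota}, the component of this image in $H^1(F(z),E)[n]$ is the restriction of $\alpha$. Hence $K(z)$ splits $\alpha$. Now apply Lemma \ref{lem:dihedral} to $\beta=\frac{n+1}{2}\alpha$.
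\end{proof}

\subsection{Examples}
In both examples $p\geq5$, and $n$ is odd and prime to $p$.

\begin{ex}
Let $S$ be an elliptic K3 surface over $\bar\F_p$ with a section, nonconstant $j$-invariant and Picard number $r$. Then $\Br(S)[n]\cong(\Z/n)^{22-r}$. Every class of order $n$ in this group is represented by a cyclic division algebra of degree $n$.
\end{ex}

\begin{ex}
Take a pencil of plane cubics over $\bar\F_p$ with nine distinct base points and nonconstant $j$-invariant. Let $C_1,\dots,C_r$ be any number of smooth members, and let $\psi_i\in H^1(C_i,\Z/n)$. By the Artin--Mumford sequence there is a unique $\alpha\in\Br(\bar\F_p(x,y))[n]$ with residue $\psi_i$ along $C_i$ and no other ramification in $\PP^2$. The $\psi_i$ split \'etale locally at the base points, so $\alpha$ is unramified along the nine exceptional curves of the blow-up. By Theorem \ref{thm:ell}, the division algebra of $\alpha$ is cyclic. The case of a single cubic is the one treated by Van den Bergh \cite{VdB}.
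\end{ex}

\end{document}
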